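\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\uH}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
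\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}

\title[Torsion CM points over function fields]{Equidistribution of CM points of every odd order over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hough conjectured that the CM points of ideal classes of a fixed odd order $k$ equidistribute on the modular surface, on average over imaginary quadratic fields, and he proved this for $k=3$. We prove the analogous statement over $\bF_q(t)$ for every odd $k$, in all characteristics that are large in terms of $k$. The constant field is fixed, and the error term saves a power of the discriminant.
\end{abstract}

\maketitle

\section{Introduction}

For an imaginary quadratic field of discriminant $-D$, let $H_k(-D)$ be the set of ideal classes of exact order $k$. When $k>1$ is odd, the heuristics of Cohen and Lenstra \cite{CL} predict that this set has one element on average. Each class $[\fa]$ also has a shape, its CM point $z_{[\fa]}$ on the modular surface. By Duke's theorem \cite{Duke}, the CM points of the full class group equidistribute for the hyperbolic probability measure $\mu$. Hough \cite{Hough} proposed a statement which combines the two.

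\begin{conjecture}[Hough]\label{conj}
Let $k>1$ be odd and let $K$ be continuous and compactly supported on the modular surface. The average of $\sum_{[\fa]\in H_k(-D)}K(z_{[\fa]})$ over fundamental discriminants with $0<D<X$ tends to $\int K\,d\mu$ as $X\to\infty$.
\end{conjecture}

Hough proved the case $k=3$. His method, which develops those of Ankeny and Chowla \cite{AC} and Soundararajan \cite{Sound}, counts solutions of $m^k=x^2+dy^2$. For $k>3$ it reaches ideals of norm up to about $X^{1/(k-2)}$. Their CM points lie in a band which moves up the cusp as $X$ grows, so a fixed function $K$ does not see them.

Over $\bF_q(t)$, with $q$ large in terms of $k$, the total number of classes of order $k$ is understood. Ellenberg, Venkatesh and Westerland \cite{EVW} found its order of magnitude, and Landesman and Levy \cite{LL} obtained the asymptotic. These results come from the topology of a covering of the space of discriminants. The location of a CM point is a finer matter. As in the work of Shende and Tsimerman \cite{ST}, it records how a point of a Jacobian sits with respect to the theta divisor, and this is not determined by the topology of the covering.

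Our main result is Conjecture \ref{conj} over $\bF_q(t)$, for every odd $k$ and in all but finitely many characteristics.

\section*{Notation and conventions}

We fix an odd $k\ge3$. The characteristic $p$ of $\bF_q$ and the genus $g$ are large in terms of $k$, and $\kappa=\overline{\bF}_q$. The letter $C$ denotes a constant depending only on $k$, which may change from line to line. Implied constants in estimates for degrees and dimensions depend only on $k$. In estimates for numbers of points they may also depend on $q$.

We put $|x|=q^{\deg x}$ on $\bF_q((1/t))$, and extend $\deg$ to algebraic extensions. The degree of a form or matrix is the largest degree in $t$ of its coefficients. The discriminant of $Q=aU^2+2bUV+cV^2$ is $D=b^2-ac$. The roots of $Q$ are those of $Q(z,1)$, and $(Q\circ\gamma)(v)=Q(\gamma v)$.

\section{Precise statement of results}

The upper half plane is replaced by
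\[
\uH=\{x+y\sqrt t:\ x,y\in\bF_q((1/t)),\ y\ne0\},
\]
on which $\PGL_2(\bF_q((1/t)))$ acts transitively, preserving $dx\,dy/|y|^2$. The ball of radius $\rho<1$ about $z$ is $\{z':|z'-z|\le\rho|z-\bar z|\}$, and the action takes balls to balls of the same radius. The group $\Gamma=\PGL_2(\bF_q[t])$ has the fundamental domain
\[
\cF=\{x+y\sqrt t:\ |x|<1,\ |y|\ge1,\ y\text{ has leading coefficient }1\},
\]
which we identify with $\Gamma\backslash\uH$. Let $\mu$ be the probability measure on $\cF$ proportional to $dx\,dy/|y|^2$. Thus $\mu\{|y|\ge q^j\}=q^{-j}$.

Let $\cD_g$ be the set of monic square-free polynomials of degree $2g+1$, and put $X=q^{2g+1}$. For $D\in\cD_g$, each ideal class of $\bF_q[t,\sqrt D]$ contains a unique ideal $\fa=[a,b+\sqrt D]$ with $a$ monic and $\deg b<\deg a\le g$. Its CM point is
\[
z_{[\fa]}=\frac{b+\sqrt D}{a}\in\cF .
\]
Write $H_k(D)$ for the set of classes of exact order $k$.

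\begin{theorem}\label{main}
For each odd $k\ge3$ there is a $p_0(k)$ with the following property. If $\bF_q$ has characteristic at least $p_0(k)$, then for every continuous, compactly supported $K$ on $\cF$,
\[
\lim_{g\to\infty}\frac1{|\cD_g|}\sum_{D\in\cD_g}\ \sum_{[\fa]\in H_k(D)}K(z_{[\fa]})=\int_{\cF}K\,d\mu .
\]
\end{theorem}

This follows from a quantitative statement, in which $K$ may vary with $g$.

\begin{theorem}\label{quant}
For each odd $k\ge3$ there are $p_0(k)$ and $\delta=\delta(k)>0$ with the following property. Let $\bF_q$ have characteristic at least $p_0(k)$. If $K$ is a $\Gamma$-invariant function on $\uH$, bounded by $1$ and constant on balls of radius $X^{-\delta}$, then
\[
\sum_{D\in\cD_g}\ \sum_{[\fa]\in H_k(D)}K(z_{[\fa]})=\Big(\int_{\cF}K\,d\mu\Big)\sum_{D\in\cD_g}|H_k(D)|+O(X^{1-\delta}).
\]
\end{theorem}

The proof of Theorem \ref{quant} does not use \cite{EVW} or \cite{LL}. To deduce Theorem \ref{main}, approximate $K$ uniformly by locally constant functions and apply \cite[Theorem 1.2.1]{LL} with the group $\mathbb Z/k\mathbb Z$. That theorem gives $\sum_{D\in\cD_g}|H_k(D)|\sim|\cD_g|$ whenever $q$ is prime to $2k$ and large in terms of $k$.

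The class group is the group of rational points on the Jacobian of $y^2=D(t)$. The classes with $\deg a\le n$ are the rational points of the Brill--Noether locus $W_n$, and $W_{g-1}$ is the theta divisor. The indicator function of $|y|\ge q^j$ therefore gives the following.

\begin{corollary}
In characteristic at least $p_0(k)$, consider the rational points of order $k$ on the Jacobians of the curves $y^2=D(t)$, $D\in\cD_g$. The proportion which lie on $W_{g-j}$ is $q^{-j}+O(X^{-\delta})$, uniformly in $j$.
\end{corollary}

We obtain nothing over $\mathbb Q$. Also, our asymptotic extends only a small power of $X$ into the cusp, and does not reach the height $X^{\frac12-\frac1k}$ at which the torsion points stop.

\section{Discussion of method}

Fix an integer $M\ge1$ and let $B(z)$ be the ball of radius $q^{-M}$ about $z$. For such a ball $B$, let $N(B)$ be the number of pairs $(D,z)\in\cD_g\times B$ for which $z$ is $\Gamma$-equivalent to the CM point of a class of discriminant $D$ killed by $k$. We do not evaluate $N(B)$. We show that it is nearly unchanged when $B$ is multiplied by $t^2$.

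\begin{proposition}\label{hecke}
There is a $\delta_0=\delta_0(k)>0$ such that, if $M\le\delta_0g$ and $z=x+y\sqrt t$ satisfies $|x|,|y|,|y|^{-1}\le q^{10M}$, then
\[
N(tB(z))-N(t^{-1}B(z))\ll C^gq^{(2-\delta_0)g}.
\]
\end{proposition}

Together with invariance under $\Gamma$, this makes $N$ nearly constant. A cruder estimate prevents the escape of mass.

\begin{proposition}\label{cusp}
For $1\le n\le g$, the number of pairs $(D,[\fa])$ with $[\fa]^k=1$ and $\deg a=n$ is $\ll C^gq^{g+n+2kg/p}$.
\end{proposition}

The two counts in Proposition \ref{hecke} are the numbers of points on two fibers of a family of varieties over $\bP^1$, of dimension about $2g$. We show that the cohomology of the fibers in degrees near $4g$ is locally constant, and hence constant. The use of vanishing cycles with small support for such a purpose goes back to Katz \cite{KatzH}, and has been developed by Sawin \cite{Sawin}.

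At most points of a compactification we trivialize the family by moving the roots of $D$. This is an isomonodromic deformation of a connection with dihedral monodromy. The tangent space argument which bounds the exceptional set is of Grauert--M\"ulich type; compare \cite{BHH,LLitt} for the effect of such deformations on vector bundles in characteristic zero.

There remain two boundary divisors, on which the support need not be small. Each can be contracted to a small set, but the two contractions are different and neither controls the intersection. We treat the intersection through the partial negativity of its normal cone. The negative directions come from the following observation: since $k$ is odd, positive integers with mean at most about $k/2$ include a positive proportion which are strictly less than $k/2$.

\section{Parameterization}

Let $F$ be a binary form of degree $k$ in $U,V$, and let $\{Q,F\}=Q_UF_V-Q_VF_U$. We use a covariant version of the norm equation,
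\begin{equation}\label{eq}
\{Q,F\}^2=4k^2D\,(F^2-4\epsilon Q^k).
\end{equation}
It is invariant under linear changes of the variables $U,V$.

\begin{lemma}\label{algebra}
Let $Q=L_1L_2$ over a field of characteristic $p$, with $D\neq0$. Then \eqref{eq} holds if and only if $F=\alpha_1L_1^k+\alpha_2L_2^k$ with $\alpha_1\alpha_2=\epsilon$.
\end{lemma}

\begin{proof}
For a suitable sign of $\sqrt D$, the operator $\theta=\{Q,\cdot\}/2\sqrt D$ multiplies $L_1^iL_2^{k-i}$ by $k-2i$. Equation \eqref{eq} reads $(kF-\theta F)(kF+\theta F)=4k^2\epsilon Q^k$. If $\epsilon=0$ one factor vanishes, and the claim follows. Otherwise the factors are multiples of complementary monomials in $L_1,L_2$. A monomial with $0<i<k$ which occurs in one factor occurs in both. Since $k$ is odd, no monomial is its own complement. The converse is immediate.
\end{proof}

\begin{proposition}\label{param}
Let $\kappa_1$ be a field of characteristic $p$, and let $Q$ be a form over $\kappa_1[t]$ with $D$ square-free of odd degree. The class of $\fa=[a,b+\sqrt D]$ is killed by $k$ if and only if \eqref{eq} has a solution with $F$ over $\kappa_1[t]$ and $\epsilon\in\kappa_1^\times$.

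In that case $F$ is unique up to a scalar, and $\deg F\le\frac k2\deg Q$. Moreover $F^2-4\epsilon Q^k=DF_1^2$ with $F_1$ over $\kappa_1[t]$. Each of $F_\pm=\frac12(F\pm\sqrt DF_1)$ is a multiple of the $k$th power of a linear factor of $Q$, and its coefficients generate the unit ideal of $\kappa_1[t,\sqrt D]$.
\end{proposition}

\begin{proof}
Put $L=aU+(b+\sqrt D)V$. Then $L\bar L=aQ$, and the coefficients of $L^k$ generate $\fa^k$. If $\fa^k=(f)$, take $F_+=L^k/f$, let $F_-$ be its conjugate, and put $F=F_++F_-$.

Conversely, by Lemma \ref{algebra} any solution is $F=\alpha L^k+\bar\alpha\bar L^k$ with $\alpha\bar\alpha a^k=\epsilon$. The two summands have integral sum and product, so they are integral. Thus $\alpha\fa^k$ is an integral ideal of norm $1$, and $1/\alpha$ generates $\fa^k$. Uniqueness holds because the units are constants. There is one place at infinity, so $\deg F_+=\deg F_-=\frac k2\deg Q$.
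\end{proof}

\subsection{The family}
Let $\Lambda$ be the lattice of quadratic forms over $\bF_q((1/t))$ with
\[
\deg a\le g,\qquad\deg b\le g-M,\qquad\deg(c+ta)\le g+1-M.
\]
Since $D=ta^2+b^2-a(c+ta)$, these forms have $\deg D\le 2g+1$. A form with $\deg D=2g+1$ belongs to $\Lambda$ exactly when it has a root in $B(\sqrt t)$. For $\gamma\in\GL_2(\bF_q((1/t)))$ put $\Lambda(\gamma)=\{Q:(Q\circ\gamma)/\det\gamma\in\Lambda\}$. Then $N(\gamma B(\sqrt t))$ counts, up to scalars, the polynomial forms in $\Lambda(\gamma)$ whose discriminant is square-free of degree $2g+1$ and whose class is killed by $k$.

Take $z$ as in Proposition \ref{hecke} and $\gamma=\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)$. For $s\in\bP^1$, consider the polynomial vectors whose value at $t=0$ lies on the line $s$. On the two charts of $\bP^1$, this module has the basis matrices
\[
\beta_s=\begin{pmatrix}t&s\\0&1\end{pmatrix},\qquad\beta_s=\begin{pmatrix}1&0\\1/s&t\end{pmatrix}.
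\]
Let $\cH\to\bP^1$ be the variety of solutions $(s,Q,F,\epsilon)$ of \eqref{eq} such that
\begin{enumerate}
\item[i.] $tQ\in\Lambda(\gamma)$, and $\epsilon$ is a non-zero constant;
\item[ii.] $Q\circ\beta_s$ and $F\circ\beta_s$ have polynomial coefficients;
\item[iii.] the discriminant of $Q\circ\beta_s$ is square-free of degree $2g+1$.
\end{enumerate}
Solutions are taken modulo $(Q,F,\epsilon)\mapsto(c_1Q,c_2F,c_1^{-k}c_2^2\epsilon)$. Condition (i) says that $Q\circ\beta_s\in\Lambda(\beta_s^{-1}\gamma)$, so by Proposition \ref{param},
\begin{equation}\label{fibers}
|\cH_0(\bF_q)|=N(t^{-1}B(z)),\qquad|\cH_\infty(\bF_q)|=N(tB(z)).
\end{equation}

The classes $[Q]$ and $[F]$ lie in fixed projective spaces $\bP$ and $\bP'$, and $\epsilon$ lies in the line bundle $\cO(-k,2)$. Let $\overline\cH$ be the closure of $\cH$ in the projective completion of this line bundle over $\bP^1\times\bP\times\bP'$.

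From now on we work in one chart, and write $Q,F$ for $Q\circ\beta_s,F\circ\beta_s$. On $\overline\cH$ these are polynomial forms with
\begin{equation}\label{degrees}
\deg Q\le h,\qquad\deg F\le kh/2,\qquad\deg D\le2g+1,
\end{equation}
for an even integer $h$ with $g\le h\le g+O(M)$. By \eqref{eq}, $\epsilon$ is finite wherever the polynomial $D$ is non-zero.

\begin{lemma}\label{limit}
Let $(Q,F,\epsilon)$ be a point of $\cH$ over $\kappa((\varpi))$, scaled so that $Q$ and $F$ are integral with non-zero reductions $Q_0,F_0$. Suppose that $\epsilon$ reduces to $0$. Let $D_0$ be the non-zero reduction of a suitable scalar multiple of $D$. Then
\[
D_0=S^2,\qquad F_0=PT^kL^k,\qquad Q_0=TLL'.
\]
Here $S,P,T\in\kappa[t]$, $S$ divides $P$, and every root of $P$ is a root of $S$. Also $L,L'$ are linear forms over $\kappa[t]$, and $L$ has coprime coefficients. The number $r$ of distinct roots of $S$ satisfies $r\le g$ and
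\begin{equation}\label{budget}
r\le\deg P\le\tfrac k2\,(h-2\deg T-2\deg L).
\end{equation}
\end{lemma}

\begin{proof}
After adjoining $\sqrt\varpi$, we may move a scalar from $D$ to $F_1$ and assume that $D$ reduces to $D_0$. By Gauss's lemma $F_1$ is then integral. Reducing $F^2-4\epsilon Q^k=DF_1^2$ shows that $D_0=S^2$ and that $S$ divides $F_0$.

Suppose $S(t_0)\ne0$. In the unique factorization domain $R=\kappa[[\varpi,t-t_0]]$, choose the square root of $D$ for which $F_+$ reduces to $F_0$. The coefficients of $F_+$ generate the unit ideal of $R[1/\varpi]$ and are not all divisible by $\varpi$, so they are coprime. Hence $F_+=L_1^k$, where $L_1$ is a linear form which divides $Q$ over $R$.

Reducing, we find that $F_0$ is a polynomial multiple of some $L^k$, with $L$ dividing $Q_0$. We also find that the multiplier has order $k\nu$ at $t_0$ for an integer $\nu$, and that $(t-t_0)^\nu L$ divides $Q_0$. Let $T$ be the product of the factors $(t-t_0)^\nu$. Then \eqref{budget} follows from \eqref{degrees}.
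\end{proof}

\section{Sheaf notation and properties}

In this section varieties are over $\kappa$. A sheaf is a constructible \'etale sheaf of $\bF_\ell$-vector spaces, for a fixed prime $\ell\ne p$. We write $\Psi$ and $\Phi$ for nearby and vanishing cycles.

Let $\cG$ be a sheaf on a variety over a curve, whose generic fiber has dimension at most $d$. The $j$th cohomology sheaf of $\Psi\cG$ is supported in dimension at most $d-j$ \cite[4.4.2]{BBD}, so it has no cohomology above degree $2(d-j)$. Since $i\le c$ and $i\le2(d-j)$ imply $i+j\le d+c/2$, the hypercohomology spectral sequence gives the following. Let $Z$ be a subvariety of the special fiber and $u$ the inclusion of an open subset of $Z$. If every sheaf extended by zero along $u$ has no cohomology on $Z$ above degree $c$, then
\begin{equation}\label{half}
H^i(Z,u_!\Psi\cG)=0\qquad(i>d+c/2).
\end{equation}
In the same way,
\begin{equation}\label{small}
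H^i_c(Z,\Psi\cG)=0\qquad(i>d+\dim Z).
\end{equation}

For a closed cone $Z$ in a vector bundle, let $\cd(Z)$ be the largest degree in which a sheaf on $Z$ that \emph{vanishes on the zero section} can have cohomology.

\begin{lemma}\label{cones}
\begin{enumerate}
\item[i.] If $\nu:Z'\to Z$ is finite and surjective, and the inverse image of the zero section is the zero section, then $\cd(Z)\le\cd(Z')$.
\item[ii.] Let $N_1,N_2$ be line bundles on $Y\times\bP^m\times\bP^n$, where $Y$ is a product of projective spaces. Suppose that $N_1$ is negative on $\bP^n$, that $N_2$ is negative on $\bP^m$, and that some $N_3=N_1^{\alpha}N_2^{\beta}$ with $\alpha,\beta>0$ is negative on both. Then the total space $E$ of $N_1\oplus N_2$ has
\[
\cd(E)\le2\dim E-\min(m,n)+3.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Stratify $Z$ so that over each stratum $\nu$ is \'etale up to a universal homeomorphism. By the trace map, any sheaf vanishing on the zero section is an iterated extension of quotients of sheaves $\nu_*\cG'$, with $\cG'$ of the same kind. Cohomology in degree $\cd(Z)$ is right exact on such sheaves, so it is non-zero for some $\nu_*\cG'$.

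(ii) First let $E'$ be a sum of line bundles which are all negative on $\bP^n$. Contracting $\bP^n$ in the zero section gives a proper map from $E'$ to a variety affine over $Y\times\bP^m$, with finite fibers off the zero section. A sheaf vanishing on the zero section has no higher direct images under this map. Artin's vanishing theorem now gives
\begin{equation}\label{artin}
\cd(E')\le\dim E'+\dim(Y\times\bP^m)\le2\dim E'-n.
\end{equation}
The same holds with $m$ and $n$ exchanged.

This deals with sheaves supported on $N_1$ or $N_2$. So let $\cG$ be extended by zero from the set $E^\circ$ where the fiber coordinates $w_1,w_2$ are both non-zero. Put $w_3=w_1^\alpha w_2^\beta$. Let $\overline E$ be the closure of $E^\circ$ in the bundle with coordinates $(w_1,w_2,w_3)\in\bP^1\times\bP^1\times\bA^1$, and extend $\cG$ by zero to $\overline E$. The open sets $E_i=\{w_i\ne\infty\}$, $i=1,2$, cover $\overline E$ and intersect in $E$.

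The spaces $E_1$, $E_2$ and $\overline E$ map properly to $N_1\oplus N_3$, $N_2\oplus N_3$ and $N_3$ respectively. These maps have fibers of dimension at most one, and take $E^\circ$ off the zero section. So \eqref{artin} bounds the degrees in which $\cG$ has cohomology on each space, with a loss of $2$. The exact sequence
\[
H^i(E_1,\cG)\oplus H^i(E_2,\cG)\to H^i(E,\cG)\to H^{i+1}(\overline E,\cG)
\]
completes the proof.
\end{proof}

The next lemma bounds the cohomology of a tube in terms of its normal cone. It uses three known results.

\emph{Specialization} \cite{Verdier}. Let $\sigma$ be a section of a vector bundle $N$, with zero locus $Y$, and let $\cK$ be a constructible complex on the base. Let $\Sp\cK$, a complex on $N|_Y$, be the nearby cycles at $\lambda=0$ of the pullback of $\cK$ to $\{\sigma=\lambda e\}$, where $e\in N$. Then $\Sp\cK$ and $\cK$ have the same $*$-restriction to $Y$, and the same $!$-restriction. Also $\Sp\cK$ is monodromic: for some $n$, its pullbacks by $(\tau,e)\mapsto\tau^ne$ and $(\tau,e)\mapsto e$ are isomorphic, where $\tau\in\Gm$. For any complex with this property, the direct image on the base equals the restriction to the zero section.

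\emph{Valuation rings} \cite[Theorem 1.7]{HS}. Over a valuation ring with algebraically closed fraction field, the direct image of a constructible complex on the generic fiber is its unique universally locally acyclic extension. Hence nearby cycles are compatible with extension of such rings, and for a ring of rank two they may be formed in two steps.

\emph{Modification} \cite{Org}. Given a constructible complex on a variety over an irreducible base, there is a modification of the base after which the formation of nearby cycles commutes with every base change.

\begin{lemma}\label{tube}
Let $\pi:\cX\to\bA^1$ have generic fiber of dimension at most $d$. Let $\sigma$ be a section of a vector bundle $N$ on $\cX$, with zero locus $Y$, and assume that $Y_0=Y\cap\pi^{-1}(0)$ is proper. Put
\[
\widetilde\cX=\{(x,e,\lambda):\ e\in N_x,\ \sigma(x)=\lambda e\}.
\]
Let $E=N|_{Y_0}$ be its fiber over $\pi=\lambda=0$, and let $Z$ be the intersection of $E$ with the closure of $\{\lambda\neq0\}$. If $\cG$ is a sheaf on $\cX$ which vanishes on $Y$, then
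\[
H^i(Y_0,\Psi\cG)=0\qquad(i>d+\cd(Z)/2).
\]
\end{lemma}

\begin{proof}
For a complex $\cK$ on $E$, let $\cK^0$ and $\cK^\infty$ be the nearby cycles at $\tau=0$ and $\tau=\infty$ of its pullback by $(\tau,e)\mapsto\tau e$. We claim that
\begin{equation}\label{ends}
R\Gamma(E,\cK^0)=R\Gamma(Y_0,\cK),\qquad R\Gamma(E,\cK^\infty)=R\Gamma(E,\cK).
\end{equation}
The first holds because $\cK^0=\Sp\cK$. For the second, let $j$ embed $E$ in its projective completion. Near the divisor at infinity, the limit of $Rj_*\cK$ as $\tau\to\infty$ is its specialization along that divisor. Its $!$-restriction to the divisor is therefore zero, so the limit is $Rj_*\cK^\infty$. The completion is proper, so passing to the limit preserves cohomology.

Now view $\widetilde\cX$ over the $(\pi,\lambda)$-plane, and pull $\cG$ back to it. For rational $\rho>0$ there are two monomial valuations $\rho^+,\rho^-$ of rank two, in which the valuation of $\lambda$ is infinitesimally larger or smaller than that of $\pi^\rho$. Define $0^+$ and $\infty^-$ in the same way. Extend each such valuation $v$ to an algebraic closure of $\kappa(\pi,\lambda)$, and let $\cK_v$ be the resulting nearby cycles on $E$.

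Choose the modification of \cite{Org} to be a sequence of point blow-ups. Then, up to isomorphism, $\cK_v$ depends only on the center of $v$ on the blown-up plane. Blowing up the common center of an interval of monomial valuations splits that interval at one rational number, and other blow-ups do not affect it. So there are $0=\rho_0<\rho_1<\dots<\rho_{n+1}=\infty$ with
\begin{equation}\label{chain}
\cK_{\rho_j^+}\cong\cK_{\rho_{j+1}^-}\qquad(0\le j\le n).
\end{equation}

We compute each $\cK_v$ in two steps. First, $\cK_{0^+}=\Sp(\Psi\cG)$, whose cohomology on $E$ is $R\Gamma(Y_0,\Psi\cG)$.

Next let $\cK_\rho$ be the ordinary nearby cycles along the curve $\lambda=\pi^\rho$. Putting $\tau=\lambda/\pi^\rho$ shows that $\cK_{\rho^+}=\cK_\rho^0$ and $\cK_{\rho^-}=\cK_\rho^\infty$. The complex $\cK_\rho$ is supported on $Z$. By \eqref{half}, applied to the complement of the zero section, $H^i(E,\cK_\rho)=H^i(Y_0,\cK_\rho)$ for $i>d+\cd(Z)/2$. By \eqref{ends}, $\cK_{\rho^-}$ and $\cK_{\rho^+}$ have the same cohomology in these degrees.

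Finally, $\cK_{\infty^-}=\Psi(\Sp\cG)$, where the specialization is taken on the geometric generic fiber of $\pi$. This specialization is monodromic and vanishes on the zero section, so its direct image on the base is zero. Its extension by direct image over the valuation ring is again monodromic, by smooth base change, and again has zero direct image on the base. The extension therefore vanishes on the zero section. So $\cK_{\infty^-}$ is monodromic and vanishes on $Y_0$, and it has no cohomology. The lemma follows from \eqref{chain}.
\end{proof}

\section{Proof of Theorems}

Let $\cJ$ be the constant sheaf on $\cH$, extended by zero to $\overline\cH$. Fix $s_0\in\bP^1(\kappa)$, and take nearby and vanishing cycles at $s_0$. In the fiber $\overline\cH_{s_0}$, let $Y_1$ be the locus where $D$ is the zero polynomial, and $Y_2$ the locus where $\epsilon=0$. The following is proved in Section \ref{critical_section}.

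\begin{proposition}\label{critical}
The fibers of $\cH$ have dimension at most $d=2g+O(M)$. There is a $\delta_1=\delta_1(k)>0$ such that, for $M\le\delta_1g$, the support of $\Phi\cJ$ outside $Y_1\cup Y_2$ has dimension at most $(2-\delta_1)g$.
\end{proposition}

The boundary is treated in Section \ref{boundary_section}.

\begin{proposition}\label{boundary}
We have $H^i(Y_1\cup Y_2,\Psi\cJ)=0$ for $i>4g-g/(2k^3)+O(M)$.
\end{proposition}

We also use a bound for Betti numbers. A subvariety of $\bA^n$ cut out in degree at most $e$ has total compactly supported Betti number at most $3(24e+12)^n$; see \cite[Corollary 1.1.4]{WZ}, which refines \cite{KatzB}.

\begin{proof}[Proof of Proposition \ref{hecke}]
On $Y_1\cup Y_2$ we have $\Phi\cJ=\Psi\cJ$. Combine the two propositions with \eqref{small}, and take $\delta_0$ small. Then $R\Gamma(\overline\cH_{s_0},\Phi\cJ)$ vanishes in degrees above $(4-2\delta_0)g-1$. By Nakayama's lemma the same holds with $\ell$-adic coefficients. Since $s_0$ is arbitrary, for $i>(4-2\delta_0)g$ the groups $H^i_c(\cH_s,\mathbb Q_\ell)$ form a lisse sheaf on $\bP^1$. Such a sheaf is geometrically constant, so Frobenius has the same trace at $0$ and at $\infty$.

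For the other degrees we bound the Betti numbers. The solutions with $\epsilon=1$ form a $\Gm$-torsor over $\cH_s$. Adjoin as variables the inverse of the leading coefficient of $D$, and the coefficients of the unique B\'ezout relation of least degree between $D$ and $D'$. This presents the torsor by equations of bounded degree in $O(g)$ variables. By the Gysin sequence, $\cH_s$ has total Betti number at most $C^g$. The proposition follows from \eqref{fibers}, the trace formula and Deligne's bound $q^{i/2}$ for the eigenvalues on $H^i_c$ \cite{Deligne}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cusp}]
The pairs are the points of a variety with coordinates $(a,b,D)$. The solutions of \eqref{eq} form a $\Gm$-torsor over it, so as above it suffices to bound its dimension. Let $\kappa_1$ be the function field of a component. We bound the space of $\kappa$-derivations $\partial$ of $\kappa_1$. The variety is immersed in the $k$-torsion of the relative Jacobian, which is \'etale over the space of $D$. Hence $\partial$ is determined by its values on the roots of $D$.

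Write $\fa^k=(f)$ with $f=x+y\sqrt D$ over $\kappa_1$. The class is non-trivial of odd order, so $xy\ne0$. Extend $\partial$ by $\partial t=0$. It maps $\kappa_1[t,\sqrt D]$ into $D^{-1/2}\kappa_1[t,\sqrt D]$, so $\partial f/f\in D^{-1/2}\fa^{-1}$. Also $\partial f/f$ is bounded at infinity. Therefore
\[
a\sqrt D\,\big(\partial f/f-\partial\bar f/\bar f\big)
\]
is a polynomial in $t$ of degree at most $g+n$. Its vanishing imposes at most $g+n+1$ linear conditions on $\partial$.

If it vanishes, then $\partial$ kills $\varphi=x^2/Dy^2$. At a root $\alpha$ of $D$ the function $\varphi$ has odd order $e$, and $\partial\varphi/\varphi$ has residue $-e\,\partial\alpha$. So $\partial\alpha=0$ unless $p\mid e$. Since $x^2$ and $Dy^2$ have degree at most $kn$, this exception occurs at no more than $2kn/p$ roots. The dimension is thus at most $g+n+1+2kn/p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
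Take $M=\lfloor\delta_0g/3\rfloor$. The set $\cF_M=\{z\in\cF:|y|<q^M\}$ is a disjoint union of at most $q^{2M}$ balls $B(z)$, all of the same measure. We claim that each satisfies
\begin{equation}\label{equal}
N(B(z))=N(B(\sqrt t))+O(C^gq^{(2-\delta_0)g}).
\end{equation}

We may apply elements of $\Gamma$ freely, and by Proposition \ref{hecke} we may multiply $O(M)$ times by $t^{\pm2}$. Conjugating a polynomial translation by $t^{2j}$ gives a translation by an element of $t^{-2j}\bF_q[t]$. The ball depends on $x$ only up to an error $q^{-M}|y|$, so we may change $x$ to any value with $|x|<1$. Move to $x=0$. If $\deg y$ is odd, apply $z\mapsto-1/z$, which replaces $y$ by $-1/ty$. Multiply by a constant and a power of $t^2$ so that $y$ has leading term $t^{-2}$. Now move $x$ to a square root of $y+ty^2$ and invert again. The new value of $y$ is $y/(x^2-ty^2)=1$, and a final translation reaches $\sqrt t$. All the points used lie in the range of Proposition \ref{hecke}, so \eqref{equal} holds.

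Let $\nu$ be the counting measure on the CM points of the non-trivial classes killed by $k$, as $D$ runs over $\cD_g$. Its total mass is at most $k^{2g}X$. By Proposition \ref{cusp}, the complement of $\cF_M$ has $\nu$-measure $\ll C^gq^{2g-M+2kg/p}$, and its $\mu$-measure is $q^{-M}$. With \eqref{equal}, this gives a constant $c$ independent of $K$ for which
\[
\int K\,d\nu=c\int K\,d\mu+O(C^gq^{2g-M+2kg/p}),
\]
provided that $X^{-\delta}\ge q^{-M}$. For $p$ large in terms of $k$, the error is $O(q^{2g-M/2})$. The case $K=1$ identifies $c$ with the total mass, up to the same error. M\"obius inversion over the divisors of $k$ passes to classes of exact order $k$.
\end{proof}

\subsection{The boundary}\label{boundary_section}
We prove Proposition \ref{boundary}. By the Mayer--Vietoris sequence it suffices to treat $Y_1$, $Y_2$ and $Y_1\cap Y_2$.

\subsubsection{The two contractions}
The maps $(s,[Q])$ and $(s,[F^2:\epsilon Q^k])$ are proper on $\overline\cH$ and injective on $\cH$. So the derived direct image of $\cJ$ under either is a sheaf. The set $Y_1$ is a union of fibers of the first map, and $Y_2$ is a union of fibers of the second. By proper base change and \eqref{small}, $H^i(Y_j,\Psi\cJ)$ vanishes when $i$ exceeds $d$ plus the dimension of the image of $Y_j$.

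On $Y_1$, the form $Q$ is a polynomial times the square of a linear form, so the image has dimension at most $h+1$. On $Y_2$ the image is determined by $[F]$. By Lemma \ref{limit}, its dimension is at most the largest value of
\[
r+\deg T+2\deg L+1\le r+h-\frac{2r}k+1\le2h-\frac{2h}k+1.
\]
Both bounds are sufficient.

\subsubsection{The intersection}
Apply Lemma \ref{tube} on $\{\epsilon\ne\infty\}$, with the section $\sigma=(D,\epsilon)$ of $\cO(2,0)^{\oplus(2g+2)}\oplus\cO(-k,2)$. Here $Y_0=Y_1\cap Y_2$, and it suffices to prove
\begin{equation}\label{cdZ}
\cd(Z)\le4h-h/k^3+O(1).
\end{equation}

Each point of $Z$ is a limit of $([Q],[F],D/\lambda,\epsilon/\lambda)$ along an arc as in Lemma \ref{limit}. On $Y_1$ the form $Q_0$ is degenerate, so $L'=RL$ for a polynomial $R$. Let $S_{ij}$ be the product of the factors $t-\alpha$ which occur with multiplicity $i$ in $S$ and $j$ in $P$, where $1\le i\le j$. The point then has the form
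\begin{equation}\label{corner}
\Big([TRL^2],\ \big[T^kL^k\textstyle\prod S_{ij}^j\big],\ w_1\prod S_{ij}^{2i},\ w_2\Big).
\end{equation}

Fix the degrees of $T$, $L$ and the $S_{ij}$, and put $m=h-\deg T-2\deg L$. Let $T,L,S_{ij}$ range over the projective spaces of all polynomials or forms of at most these degrees, and let $R$ range over $\bP^m$. Over the product of these spaces, $w_1$ and $w_2$ are the coordinates of line bundles with classes
\[
N_1=2[Q]-2[S],\qquad N_2=2[F]-k[Q],
\]
where a bracket denotes the pullback of a hyperplane class. Formula \eqref{corner} defines a finite map on the total space $E$ of $N_1\oplus N_2$, and the inverse image of the zero section is the zero section. The images of finitely many such maps cover $Z$. By Lemma \ref{cones}(i) it is enough to bound $\cd(E)$ for each. Note that
\[
\dim E=h+r+3\le2h+3.
\]

If $r\le h-h/(2k+2)$, then $\cd(E)\le2\dim E$ suffices. Suppose that $r$ is larger. By \eqref{budget}, $m\ge2r/k\ge h/k$. Also $\deg P\le kh/2$, so at most $kh/(k+1)$ roots have $j\ge(k+1)/2$. At least $h/(2k+2)$ roots therefore have $j\le(k-1)/2$. There are at most $k^2/4$ such pairs $(i,j)$, so one of them has $n=\deg S_{ij}\ge h/k^3$.

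On the factor $\bP^m\times\bP^n$ belonging to $R$ and this $S_{ij}$, the bidegrees are
\[
N_1:\ (2,-2i),\qquad N_2:\ (-k,2j).
\]
The bundle $N_1^{2k-1}N_2^4$ has bidegree $(-2,\ 8j-(4k-2)i)$. Both entries are negative, because $8j\le4k-4$. Lemma \ref{cones}(ii) now gives \eqref{cdZ}. This proves Proposition \ref{boundary}.

\section{The critical locus}\label{critical_section}

It remains to prove Proposition \ref{critical}. Let $\cU$ be the variety of pairs $(Q,F)$, normalized by $\epsilon=1$, which represent points of $\overline\cH_{s_0}\setminus(Y_1\cup Y_2)$. On $\cU$ the polynomial $D$ divides $F^2-4Q^k$, because this property passes to limits by Gauss's lemma.

Let $W$ be the image of the finite map
\[
(u_1,u_2)\mapsto(u_1u_2,\ u_1^k+u_2^k)
\]
on pairs of linear forms. We regard such a pair as the rows of a matrix $A$. Over $D\ne0$ the map is an \'etale torsor under left multiplication by the dihedral group $G$ of order $2k$. This group is generated by the exchange of rows and the matrices $\diag(\zeta,\zeta^{-1})$ with $\zeta^k=1$.

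By Lemma \ref{algebra}, each point of $\cU$ comes from such a matrix $A$, with $(\det A)^2=4D$. The $u_i^k$ are the roots of $Z^2-FZ+Q^k$, so the entries of $A$ are integral over $\kappa[t]$ and have degree at most $h/2$. They generate a Galois extension $\mathcal L$ of $\kappa(t)$, unramified away from $\infty$ and the roots of $D$. Its group $G'\subset G$ acts on $A$ from the left. Hence
\[
\Omega=A^{-1}\frac{dA}{dt}\in\Mat_2(\kappa(t)).
\]
Call $\psi\in\Mat_2(\kappa[t])$ a \emph{covector} at $(Q,F)$ if $\tr(\psi\Omega)$ is a polynomial.

\begin{lemma}\label{flow}
There is an $M_1=O(M)$ such that $\Phi\cJ$ vanishes at each point of $\cU$ having no non-zero covector of degree less than $M_1$.
\end{lemma}

\begin{proof}
Let $\cW$ be the scheme of triples $(s,Q,F)$ for which $(Q,F)$ is a polynomial map to $W$, and
\begin{equation}\label{lattices}
Q\circ\beta_s^{-1}\in t^{-1}\Lambda(\gamma),\qquad\deg(F\circ\beta_s^{-1})\le kh/2.
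\end{equation}
Let $\Delta$ be the discriminant of $D$, viewed as a binary form of degree $2g+2$. The pullback of $\cJ$ to the torsor $\epsilon=1$ is, near our point, the constant sheaf on $\{\Delta\ne0\}\subset\cW$ extended by zero. It suffices to show that $\cW$, together with the divisor $\Delta=0$, is \'etale locally a product over the $s$-line. By Artin approximation \cite{Artin} it is enough to do this formally.

Choose $M_1=O(M)$ so that matrices congruent to $1$ modulo $t^{-M_1}$ preserve the conditions \eqref{lattices}. Under the residue pairing, the hypothesis says that
\begin{equation}\label{surj}
\Mat_2\big(\kappa((1/t))\big)=\kappa[t]\,\Omega+\Mat_2(\kappa[t])+t^{-M_1}\Mat_2(\kappa[[1/t]]).
\end{equation}

Let $(R,\fm)$ be an Artin local $\kappa$-algebra, and let $(s,Q,F)\in\cW(R)$ deform our point. The matrix $A$ lifts uniquely to $R((t^{-1/2k}))$. Given another deformation $s'$ of $s_0$, we solve
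\begin{equation}\label{iso}
A(t)^{-1}A(t+\xi)\,\eta=\theta\,\beta_s^{-1}\beta_{s'}
\end{equation}
for
\[
\xi\in\fm[t],\qquad\eta\in1+\Mat_2(\fm[t]),\qquad\theta\in1+t^{-M_1}\Mat_2(\fm[[1/t]]).
\]
Both sides have entries in $R((1/t))$, by Galois invariance. The linearization is $\xi\Omega+(\eta-1)-(\theta-1)$, which is surjective by \eqref{surj}. Fix a linear right inverse. Successive approximation then gives a solution which is functorial in $R$, and trivial when $s'=s$.

Put $(\tilde Q,\tilde F)=(Q,F)(t+\xi)\circ\eta$. This is a polynomial map to $W$. By \eqref{iso} it equals $(Q,F)\circ\theta\beta_s^{-1}\beta_{s'}$, so it satisfies \eqref{lattices} for $s'$. Its discriminant is
\[
\tilde D=D(t+\xi)(\det\eta)^2=D\,(\det\theta)^2.
\]
So $D$ and $\tilde D$ define isomorphic finite subschemes of $\bP^1_R$, and $\Delta$ changes by a unit.

Taking $s=s_0$, and then $s'=s_0$, we obtain maps in both directions between the completions of $\cW$ and $\cW_{s_0}\times\bA^1$. They lie over the $s$-line, preserve the ideal of $\Delta$, and are the identity on the fiber at $s_0$. On complete local rings they are surjective by Nakayama's lemma. A surjective endomorphism of a Noetherian ring is injective, so they are isomorphisms.
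\end{proof}

\begin{lemma}\label{repeated}
The locus in $\cU$ where $D$ has at most $n$ simple roots has dimension at most $3g/2+n/4+O(M)$.
\end{lemma}

\begin{proof}
Fix $D$. Since $p\nmid2k$, there are finitely many possibilities for $\mathcal L$ and its action on $A$. For each, the integral column vectors over $\mathcal L$ which transform by this action form a free $\kappa[t]$-module $E_0$ of rank two. The columns of $A$ span a submodule $E$. At a root of $D$ of multiplicity $e$, its colength is at most $\lfloor e/2\rfloor$, so it depends there on at most $\lfloor e/2\rfloor$ parameters.

When $e=2$ there are in fact finitely many choices. Indeed, if the colength is $1$, then a basis of $E_0$ has unit determinant at the root. So $E$ is determined there by the line spanned by the reductions of the columns of $A$. Since $D$ divides $(u_1^k-u_2^k)^2$, this is one of $k$ lines.

Counting its position, a multiple root thus contributes at most $3e/4$ parameters. So the pairs $(D,E)$ depend on at most $\frac14n+\frac34\deg D+1$ parameters.

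It remains to choose a basis of $E$ of degree at most $h/2$. The degrees of a reduced basis have sum at least $\deg\det A=\frac12\deg D$. So, if such a basis exists, the vectors of degree at most $h/2$ form a space of dimension at most $h-\frac12\deg D+2$. The longer basis vector determines the shorter up to two constants. Adding these counts proves the lemma.
\end{proof}

Taking $n=2g+1$ gives the first assertion of Proposition \ref{critical}.

To a tangent vector $(\dot Q,\dot F)$ attach $v=A^{-1}\dot A\in\Mat_2(\kappa(t))$. This determines the tangent vector, and $\dot\Omega=v'+[\Omega,v]$.

\begin{lemma}\label{poles}
Suppose that $\deg D\ge2g-r$, where $r\ge M$. Let $v$ come from the tangent vector of a formal arc in $\cU$. Then $D^k\Omega$ and $D^kv$ are polynomial, and $\Omega$ and $v$ have degree at most $O(r)$. At a simple root $\alpha$ of $D$, inertia acts by a reflection, and
\[
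\Omega=\frac{R_\alpha}{t-\alpha}+\text{regular},\qquad v=-\frac{\dot\alpha R_\alpha}{t-\alpha}+\text{regular},
\]
where $R_\alpha$ has rank one and trace $\frac12$.
\end{lemma}

\begin{proof}
The entries of $k\dot AA^{-1}$ are coefficients of $\dot F\circ A^{-1}$. The same holds for the derivative in $t$. Since $\sqrt DA^{-1}$ is integral of degree at most $h/2$, the first claims follow from \eqref{degrees}.

Along the arc, work over $R=\kappa[[\varpi,t-\alpha]]$ and put $\tau=t-\alpha(\varpi)$. After a change of variables over $R$ we have $Q=U^2-\tau V^2$. Up to exchange, $u_1=c(U+\sqrt\tau V)$ and $u_2=c^{-1}(U-\sqrt\tau V)$. The first two coefficients of $F$ show that $c^k+c^{-k}$ and $\sqrt\tau(c^k-c^{-k})$ lie in $R$. So $c^k$ is a unit of norm $1$ in $R[\sqrt\tau]$. As $k$ is odd, the same is true of $c$ after multiplication by a $k$th root of unity. We may then absorb $c$ into the change of variables. Thus, up to $G$,
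\[
A=\begin{pmatrix}1&\sqrt\tau\\1&-\sqrt\tau\end{pmatrix}\eta,\qquad\eta\in\GL_2(R),
\]
and the remaining claims follow by differentiation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{critical}]
Put $r=\delta_1g$, and suppose that the support has dimension greater than $2g-r$. Call a polynomial matrix \emph{small} if its degree is $O(r)$. The implied constants below are enlarged a bounded number of times and do not depend on $\delta_1$. By Lemma \ref{repeated}, at a general point of any subvariety of $\cU$ of dimension $2g-O(r)$, the polynomial $D$ has $2g-O(r)$ simple roots.

\emph{Step 1. A flat space of small matrices.} Suppose that $Z\subset\cU$ is irreducible, of dimension $2g-O(r)$. Suppose that $\psi_1,\dots,\psi_i$ are small, independent over $\kappa(t)$, and covectors at every point of $Z$, with each polynomial $\tr(\psi_j\Omega)$ constant on $Z$. By Lemma \ref{flow} such data exist with $i=1$. Indeed, $\psi$ and $\tr(\psi\Omega)$ have degree $O(r)$, so fixing them costs $O(r)$ dimensions.

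Take a general smooth point of $Z$. By Lemma \ref{poles}, $O(r)$ linear conditions on a tangent vector make $v$ regular at the multiple roots of $D$, and make $v$ and each $\psi_jv$ vanish at infinity. We obtain a space $\cT$ of tangent vectors
\[
v=\sum_{\alpha\text{ simple}}\frac{c_\alpha R_\alpha}{t-\alpha},
\]
of codimension $e=O(r)$ in the space of all $(c_\alpha)$. Let $\cE\subset\Mat_2(\kappa(t))$ be the orthogonal complement of $\cT$ for the trace form.

The space $\cE$ is spanned by small covectors. To see this, note that $\cT$ is spanned by vectors with at most $e+1$ non-zero $c_\alpha$. By Cramer's rule, $\cE$ is spanned by small matrices $\psi$. All but at most $e$ of the coordinates $c_\alpha$ are non-zero on $\cT$, and at these roots taking residues gives $\tr(\psi(\alpha)R_\alpha)=0$. Multiplying $\psi$ by a polynomial of degree $O(r)$ removes the other poles of $\tr(\psi\Omega)$.

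Put $\nabla\psi=\psi'+[\Omega,\psi]$. We claim that $\cE$ contains each $\psi_j$ and $\nabla\psi_j$. For $v\in\cT$, the function $\tr(\psi_jv)$ has no poles, because $\psi_j$ is a covector. It vanishes at infinity, so it is zero. Also $\tr(\psi_j\dot\Omega)=0$, whence
\[
\tr\big((\nabla\psi_j)v\big)=\tr(\psi_jv)'-\tr\big(\psi_j(v'+[\Omega,v])\big)=0.
\]

If $\dim\cE>i$ at a general point, then we can fix one more small covector and its trace, at a cost of $O(r)$ dimensions, and repeat. The process stops with $i\le4$. We then have a point at which $\cE$ is non-zero, spanned by small matrices, and stable under $\nabla$.

\emph{Step 2. Invariance under monodromy.} Let $\cE'\subset\Mat_2(\mathcal L)$ be the span of $A\cE A^{-1}$. It is stable under $d/dt$. So each ratio of its Pl\"ucker coordinates has derivative zero, and equals $w^p$ for some $w\in\mathcal L$. The Pl\"ucker coordinates may be taken integral, of degree at most $4h+O(r)\le5g$. Hence $w$ has degree at most $10kg/p$ as a function on the curve of $\mathcal L$. By Castelnuovo's inequality, $\kappa(t,w)$ has genus at most $20k^2g/p$.

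Since $k$ is odd, the reflections in $G'$ are conjugate and generate $G'$. So every non-trivial subextension of $\mathcal L$ is ramified at every simple root of $D$, and has genus at least $g-O(r)$. For large $p$ this forces $w\in\kappa(t)$. Thus $\cE'$ is defined over $\kappa(t)$. The Galois group acts on $A\cE A^{-1}$ by conjugation, so $\cE'$ is stable under conjugation by $G'$.

\emph{Step 3. Contradiction.} Suppose that $G'$ has order $2$, generated by $\iota$. The non-zero entries of $A-\iota A$ are then polynomial multiples of the square root of the square-free part of $D$. They have degree at least $g-O(r)$, which exceeds $h/2$ when $\delta_1$ is small. So $G'$ is dihedral of order at least $6$.

Under $G'$, the space of matrices is the sum of three non-isomorphic absolutely irreducible representations: the scalars, the line through $\diag(1,-1)$, and the antidiagonal matrices. Hence $\cE'$ is a sum of some of these. It does not contain the scalars, because $\tr v=\sum c_\alpha/2(t-\alpha)$ is non-zero for non-zero $v\in\cT$. It is not $\mathfrak{sl}_2$, because the residues $R_\alpha$ have rank one and so $\cT$ does not consist of scalars.

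Therefore either $\cE$ or $\cE^\perp\cap\mathfrak{sl}_2$ is the line through
\[
\sqrt D\,A^{-1}\diag(1,-1)A\in\Mat_2(\kappa(t)).
\]
In either case this line contains a non-zero small matrix. Its determinant is $-D$ times a non-zero square, so it vanishes at all $2g-O(r)$ simple roots of $D$. But it is a polynomial of degree $O(r)$. This is impossible once $\delta_1$ is small enough.
\end{proof}

\end{document}
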